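\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\T{\mathbb T}\def\E{\mathbb E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cP{\mathcal P}
\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\bw{\mathbf w}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Diagonal systems of large degree]{Smooth Weyl sums and the convexity barrier\\ for diagonal systems of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
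\subjclass[2020]{11L15, 11D72, 11P55, 11B30}
\keywords{Exponential sums, Hardy--Littlewood method, smooth numbers}

\begin{abstract}
Consider $t$ diagonal equations whose degrees are distinct, are at most $k$, and have sum $K$. When $k$ is large in terms of $t$, we show that the associated Weyl sum over a suitable set of positive density has $s$-th moment of the optimal order for $s\ge 2K+O(k\log 2t)$. Here the implicit constant is absolute, and no such estimate is possible for $s<2K$. We deduce the non-singular Hasse principle in the same range. In particular, for a sufficiently large fixed number of equations of distinct, large and comparable degrees, one comes within a factor $1+\varepsilon$ of the convexity barrier.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
A system of diagonal equations of total degree $K$ is expected to yield to the circle method once it has more than $2K$ variables. This threshold, the convexity barrier, corresponds to square-root cancellation in the underlying exponential sums. It is attained for Vinogradov systems, owing to work of Wooley \cite{Woo2016,Woo2019} and of Bourgain, Demeter and Guth \cite{BDG}, and for certain systems closely related to these. Far less is known when many degrees are missing.

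Our object is to approach the barrier with no assumption on the pattern of the degrees. Let $N(X)$ be the number of integral solutions $\mathbf x\in[-X,X]^s$ of
\begin{equation}\label{1.1}
c_{j,1}x_1^{k_j}+\ldots+c_{j,s}x_s^{k_j}=0\qquad(1\le j\le t),
\end{equation}
where the $c_{j,i}$ are non-zero integers and $1\le k_1<\ldots<k_t\le k$. Put $K=k_1+\ldots+k_t$. In this section $C$ denotes a sufficiently large absolute constant, and $k_0(t)$ a sufficiently large number depending only on $t$.

\begin{theorem}\label{T1.1}
Let $k\ge k_0(t)$ and $s\ge 2K+Ck\log(2t)$. If the system \eqref{1.1} has non-singular solutions in $\R$ and in every field $\Q_p$, then $N(X)\gg X^{s-K}$.
\end{theorem}

Thus the number of variables needed beyond the barrier grows only logarithmically with the number of equations. If the degrees all lie between $k/2$ and $k$, for example, then $(2+O(t^{-1}\log 2t))K$ variables suffice.

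For general degrees, Vinogradov's mean value theorem requires about $k^2$ variables, while Wooley's theory of exponential sums over smooth numbers \cite{Woo1997} requires a number of order $k\log k$ when $t$ is fixed. In either case the ratio to $2K$ is unbounded as $k\to\infty$. The barrier itself has been reached in special situations. Brandes and Parsell \cite{BP} treat superpositions of Vinogradov systems. Brandes and Wooley \cite{BW} treat $v$ cubic and $u\ge 3v$ quadratic equations, and they raise the problem of obtaining results of this quality for wider classes of systems. Wooley \cite{Woo2026a,Woo2026b} has recently proved the main conjecture for certain incomplete Vinogradov systems. In another direction, Chow and Dietmann \cite{CD} have shown that $O(k)$ variables suffice in Waring's problem. Their constant was reduced by Davidson \cite{Dav}, and further in \cite{DW}, where it is about $6.19$ for large $k$.

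Theorem \ref{T1.1} comes from a mean value estimate. In \S\ref{S2} we define a set $\cA(X)\subseteq[1,X]$ of smooth numbers, depending only on $k$ and $X$, with $|\cA(X)|\gg_kX$. Write
\[
F(\alpha)=\sum_{x\in\cA(X)}e(\alpha_{k_1}x^{k_1}+\ldots+\alpha_{k_t}x^{k_t}).
\]

\begin{theorem}\label{T1.2}
Let $k\ge k_0(t)$ and $s\ge 2K+Ck\log(2t)$. Then
\[
\int_{[0,1)^t}|F(\alpha)|^s\d\alpha\ll X^{s-K}.
\]
\end{theorem}

A neighbourhood of the origin shows that this is the true order of magnitude. For $s\ge 2$ the integral is at least $|\cA(X)|^{s/2}$, so the coefficient of $K$ cannot be reduced. Cauchy's inequality gives the following consequence for the Hilbert--Kamke problem with arbitrary exponents.

\begin{corollary}\label{C1.3}
Let $k\ge k_0(t)$ and $s\ge K+Ck\log(2t)$. Then the number of distinct vectors $(x_1^{k_j}+\ldots+x_s^{k_j})_{1\le j\le t}$ with integers $1\le x_i\le X$ has order $X^K$.
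\end{corollary}

This conclusion is plainly false for $s<K$.

Degrees may also be repeated. Consider the system
\begin{equation}\label{1.2}
c^{(l)}_{h,1}x_1^l+\ldots+c^{(l)}_{h,s}x_s^l=0\qquad(1\le h\le r_l,\ l\in\{k_1,\ldots,k_t\}),
\end{equation}
with integral coefficients. As in \cite{BP,BW}, we call it \emph{highly non-singular} if, for each $l$, every $r_l\times r_l$ minor of $(c^{(l)}_{h,i})$ is non-zero. Put $K^*=\sum_llr_l$ and $r=\max_lr_l$. Theorem \ref{T1.1} is the case $r=1$ of the next result.

\begin{theorem}\label{T1.4}
Let $k\ge k_0(t)$ and $s\ge 2K^*+Crk\log(2t)$. Suppose that \eqref{1.2} is highly non-singular, and has non-singular solutions in $\R$ and in every field $\Q_p$. Then it has $\gg X^{s-K^*}$ integral solutions in $[-X,X]^s$.
\end{theorem}

These results stop short of the main conjecture. We do not reach $s=2K+1$, we count only solutions in which most variables are smooth, and the value of $k_0(t)$ given by the proof is very large. For a single equation we do not improve the constants of \cite{Dav,DW}.

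Our starting point is the method of Chow and Dietmann \cite{CD}. If a smooth Weyl sum has size $X/L$ at $\alpha$, then a shorter sum is correspondingly large at $(m^l\alpha_l)_l$ for many $m$, and one counts the large values in a fibre of this dilation. Their Gram matrix argument, which we adapt in Lemmata \ref{L4.3} and \ref{L4.4}, applies when $L$ is a small power of $X$. To obtain the coefficient $2$ one needs the fibres to be small for $L$ almost as large as $X^{1/2}$. Pointwise estimates for the entries of the Gram matrix cannot achieve this.

We proceed in two steps. First, an entropy argument shows that a large fibre is approximately a product over many primes. The large value is then accounted for by a set of significantly more than $X$ pairs $(x,y)$, on which many polynomial phases $w(x)-w(y)$ are strongly biased. Second, we prove in Theorem \ref{T3.1} that the number of such phases modulo $p^k$ is at most about $p^k$, although $p^K$ are available. The obstacle here is that complete sums to prime power moduli need not exhibit square-root cancellation. We count their degenerate stationary points one $p$-adic digit at a time, using the polynomial method for tangencies due to Ellenberg, Solymosi and Zahl \cite{ESZ,Zahl}.

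\medskip\noindent\textbf{Notation.}
Put $\cK=\{k_1,\ldots,k_t\}$, $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. We identify $\alpha\in\T^{\cK}$ with the polynomial $\alpha(x)=\sum_{l\in\cK}\alpha_lx^l$, and write $m\circ\alpha$ for $\alpha(mx)$. For $m\ge1$ the map $\alpha\mapsto m\circ\alpha$ preserves measure and is $m^K$-to-one. The symbol $\oint$ denotes integration over the whole torus. Always $k$ is large in terms of $t$, and $X$, $P$ and the prime $p$ are large in terms of $k$. Constants implicit in $\ll$ may depend on $k$, $s$ and the coefficients of the equations, and $o(1)$ tends to zero as $P$ or $p$ tends to infinity with these fixed. A \emph{weight} is a non-negative measure of total mass at most $1$. Shannon entropy is denoted by $H$, with logarithms to base $p$ in \S\S\ref{S2}--\ref{S3} and to base $P$ in \S\ref{S4}.

\section{Preliminaries and auxiliary estimates}\label{S2}
Put $n=k^{10}$, and define $P$ by $X=P^{n+1/2}$. For $1\le i\le n$, let $\cP_i$ be the set of primes $p$ with
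\[
P^{1+(i-1)/(4n^2)}<p\le P^{1+i/(4n^2)}.
\]
These sets are disjoint, and $|\cP_i|\ge P$. When $\Gamma\subseteq\{1,\ldots,n\}$, let $\cM(\Gamma)$ be the set of products $\prod_{i\in\Gamma}p_i$ with $p_i\in\cP_i$. Its elements lie between $P^{|\Gamma|}$ and $P^{|\Gamma|+1/4}$. Write $\cM_j=\cM(\{1,\ldots,j\})$. Following the constructions of \cite{CD,Dav}, we take
\[
\cA(X)=\{yz:\ z\in\cM_n,\ 1\le y\le X/z\}.
\]
Here $P^{1/4}\le X/z\le P^{1/2}$, so the representation $yz$ is unique. By Mertens' theorem, $\sum_{z\in\cM_n}1/z$ tends to a limit $c_k>0$, and $|\cA(X)|\sim c_kX$.

We quote three results. The first two are \cite[Theorems 1.5 and 1.6]{Woo2012}. The third combines the Balog--Szemer\'edi--Gowers theorem with the Pl\"unnecke--Ruzsa inequalities (see \cite[Chapters 2 and 6]{TV}).
\begin{enumerate}
\item[(A)] If $2\le i\le D$ and $\beta_i$ is rational with denominator $q\le Y^i$, then for each $\varepsilon>0$,
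\[
\sum_{1\le y\le Y}e(\beta_1y+\ldots+\beta_Dy^D)\ll_{D,\varepsilon}Y^{1+\varepsilon}(q^{-1}+Y^{-1}+qY^{-i})^{1/(2D(D-1))}.
\]
\item[(B)] If $|\sum_{1\le x\le X}e(\alpha(x))|\ge X^{1-1/(4k^2)}$, then there are integers $q$ and $a_l$ with $1\le q\le X^{1/k}$ and $|q\alpha_l-a_l|\le X^{1/k-l}$ for $l\in\cK$.
\item[(C)] If a finite subset $S$ of an abelian group has at least $|S|^3/L$ additive quadruples, with $L\ge2$, then some $S'\subseteq S$ satisfies $|S'|\ge L^{-c}|S|$ and $|5S'-4S'|\le L^c|S'|$. Here $c$ is absolute, and $jS'$ denotes a $j$-fold sumset.
\end{enumerate}
We also note that for a real random variable $\Delta$ and $b>1$,
\begin{equation}\label{2.1}
\E\,b^{\Delta}\le1\quad\text{implies}\quad\E\max(\Delta,0)\le1/\log b.
\end{equation}

Let $1\le i\le k<p$. The \emph{jet} of $u\in\F_p[T]$ at $\xi\in\F_p$ is the point $(\xi,u(\xi),\ldots,u^{(i-1)}(\xi))$ of $\F_p^{i+1}$. In the next two lemmata $u$ and $\tilde u$ denote polynomials of degree at most $k$. The first is a variant of the arguments of \cite{ESZ,Zahl}.

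\begin{lemma}\label{L2.1}
Given $\cF\subseteq\F_p^{i+1}$, one can assign to each $u$ a set $\Lambda(u)\subseteq\F_p$ of size at most $k(i+1)|\cF|^{1/(i+1)}$ with the following property. If $u\ne\tilde u$ have the same jet at $\xi$, and this jet lies in $\cF$, then $\xi\in\Lambda(u)\cup\Lambda(\tilde u)$.
\end{lemma}

\begin{proof}
It suffices to show that every non-empty family of polynomials has a member sharing at most $k(i+1)|\cF|^{1/(i+1)}$ jets in $\cF$ with other members, for then we may remove the polynomials one at a time. Suppose that some family has no such member. Let $Q(T,Y_0,\ldots,Y_{i-1})$ be a non-zero polynomial of least degree vanishing at all shared jets in $\cF$. Counting coefficients gives $\deg Q\le(i+1)|\cF|^{1/(i+1)}$. For each member $u$, the polynomial $Q(T,u,\ldots,u^{(i-1)})$ has more than $k\deg Q$ zeros in $\F_p$. Hence it vanishes identically, and $\deg Q<p$. In particular $Q$ involves some $Y_l$, and we take $l$ maximal.

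Suppose that distinct members $u,\tilde u$ share a jet at $\xi$, and that $u-\tilde u$ vanishes there to exact order $\mu\ge i$. Subtract the two identities and examine the coefficient of $(T-\xi)^{\mu-l}$. This shows that $\partial Q/\partial Y_l$ vanishes at the shared jet. Since this derivative is a non-zero polynomial, we have contradicted the minimality of $Q$.
\end{proof}

\begin{lemma}\label{L2.2}
Let $u,\tilde u,\xi$ be random, with $\xi$ independent of $u$. Suppose that $u$ and $\tilde u$ are always distinct and have the same jet $\phi$ at $\xi$. Then
\[
H(\phi)\ge(i+1)H(\xi\mid\tilde u)-o(1),
\]
uniformly in the joint distribution.
\end{lemma}

\begin{proof}
Put $b=-\log_p\Pr(\xi)$ and $\tilde b=-\log_p\Pr(\xi\mid\tilde u)$. Since $\E\,p^{\tilde b-b}\le1$, we have $\E\min(b,\tilde b)\ge H(\xi\mid\tilde u)-o(1)$ by \eqref{2.1}. Let $\nu(\phi)$ be the largest integer $\nu\le(i+1)\log_2p$ with $\Pr(\phi)\le2^{-\nu}$. At most $2^{\nu+1}$ jets have a given value of $\nu$, and Lemma \ref{L2.1} supplies sets $\Lambda_\nu(u)$ for these jets. Then
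\[
\E\,p^{\min(b,\tilde b)}2^{-\nu(\phi)/(i+1)}\le\sum_\nu2^{-\nu/(i+1)}\,\E\bigl(p^b1_{\xi\in\Lambda_\nu(u)}+p^{\tilde b}1_{\xi\in\Lambda_\nu(\tilde u)}\bigr)\ll\log p.
\]
Jensen's inequality now gives $\E\min(b,\tilde b)\le H(\phi)/(i+1)+o(1)$.
\end{proof}

We turn to stationary phase. A \emph{disc} of depth $a$ is a set $I=\xi+p^a\Z_p$ with $0\le\xi<p^a$. It has measure $|I|=p^{-a}$, and its \emph{children} are its $p$ subdiscs of depth $a+1$. Let $V_h$ be the group of $w\in\T^{\cK}$ with $p^hw=0$. For $h\le k$ and $w\in V_h$, let $\dot w\in(\Z/p^h\Z)[T]$ be the derivative of the numerator of $w$ over $p^h$. Put $\dot w_I(T)=\dot w(\xi+p^aT)$, and let $v(w,I)$ be the largest $v\le h$ with $p^v\mid\dot w_I$. As $p>k$, one has $v(w,\Z_p)\ge v$ if and only if $w\in V_{h-v}$.

Suppose that $v(w,\Z_p)\le h-2$. We call $\Z_p$ \emph{critical} for $w$. We also call a disc $I\subseteq\Z_p^\times$ of depth $a$ critical if $a+v(w,I)\le h-2$ and $v(w,\cdot)$ is larger on $I$ than on its parent. A non-critical child of a critical disc is \emph{terminal} if it lies in $\Z_p^\times$.

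\begin{lemma}\label{L2.3}
Let $w\in V_h$.
\begin{enumerate}
\item[(i)] Along the chain of discs containing a given unit, the increments of $v(w,\cdot)$ are non-negative, non-increasing and less than $t$. Each disc has at most $k$ children with positive increment.
\item[(ii)] If $v(w,\Z_p)\le h-2$, then the terminal discs partition $\Z_p^\times$. If a disc $D$ lies in a terminal child of $I$ and $\int_De(w(x))\d x\ne0$, then $|D|\le p^{v(w,I)-h+t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\dot w$ to $\Z_p[T]$, and let $c_i$ be its Taylor coefficients at a unit $x$. For the disc $I$ of depth $a$ containing $x$, we have
\[
v(w,I)=\min\bigl(h,\ \min_i(\ord_pc_i+ia)\bigr),
\]
which is concave and non-decreasing in $a$. The matrix with entries $\binom{l-1}{i}$, for $l\in\cK$ and $0\le i<t$, is invertible modulo $p$ by Vandermonde's formula. So for $w\ne0$ the minimum at $a=0$ is attained with $i<t$. A child has positive increment only if its last digit is a root of the non-zero reduction of $p^{-v(w,I)}\dot w_I$. This proves (i). It also shows that ancestors of critical discs are critical, whence the partition in (ii).

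Let $I'$ be a terminal child of $I$, where $I$ has depth $a$ and $v(w,I)=v$. If $v(w,I')>v$, then $a+1+v(w,I')\ge h-1$, and so $|I'|\le p^{v-h+t}$. Otherwise $\ord_pc_0=v$ and $\ord_pc_i\ge v-ia$ at every $x\in I'$. With $b=h-v-1\ge a+1$, Taylor's formula gives
\[
w(x+p^by)\equiv w(x)+c_0y/p^{v+1}\pmod1.
\]
The integral over any subdisc of $I'$ of depth at most $b$ therefore vanishes.
\end{proof}

\section{The local estimate}\label{S3}
A \emph{box} is a product $B=I\times J$ of two discs. Its \emph{shape} is the pair of their depths, and $|B|=|I||J|$. For a weight $\sigma$ on $(\Z_p^\times)^2$ and $w\in V_k$, put
\[
\widehat\sigma(w)=\int e(w(x)-w(y))\d\sigma(x,y).
\]

\begin{theorem}\label{T3.1}
Given $t$ and $0<\gamma<\frac12$, there is $\eta\in(0,\gamma/2)$ such that the following holds when $k$ is large in terms of $t$ and $\gamma$. Let $\frac12+\gamma\le d\le1$, and suppose that $\sigma(B)\le p^{\eta k}|B|^d$ for all boxes with depths at most $k$. Then
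\[
\bigl|\{w\in V_k:|\widehat\sigma(w)|\ge p^{-\eta k}\}\bigr|\le p^{(2-2d+\gamma)k}.
\]
\end{theorem}

The exponent on the right is independent of $t$. The uniform measure on the diagonal $x=y$ shows that there is no such bound for $d=\frac12$.

Let $\delta>0$ be small in terms of $t$ and $\gamma$, and put
\[
R=\lceil t/\delta\rceil,\qquad\eta=2^{-R-1}\delta,\qquad\tau=2-2d+\gamma/2,
\]
so that $0<\tau<1$. We assume that $k\ge1/\delta$. In this section the constant in $O(\delta k)$ depends only on $t$, and $A\lesssim B$ means $A\le p^{O(\delta k)}B$. This notation absorbs factors of size $O_k(p^{O(t)})$. Suppose throughout that the conclusion of the theorem fails.

We first find a set of biased phases that is nearly closed under addition. This use of nested large spectra is familiar from the work of Bourgain, Glibichuk and Konyagin \cite{BGK}.

\begin{lemma}\label{L3.2}
There are an integer $h$ with $\gamma k/(4t)\le h\le k$ and a non-empty set $S\subseteq V_k$, on which $|\widehat\sigma|\ge p^{-\delta k}$, such that $W=S-S$ lies in $V_h$ and
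\begin{equation}\label{3.1}
|(W+W)\cap(w+V_{h-v})|\lesssim p^{-\tau v}|S|\qquad(w\in V_h,\ 0\le v\le h).
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_0=p^{-\eta k}$ and $\rho_{i+1}=\rho_i^2/2$, so that $\rho_R\ge p^{-\delta k}$. Let $S_i$ be the set of $w\in V_k$ with $|\widehat\sigma(w)|\ge\rho_i$. Since $|V_k|=p^{tk}$, some $i<R$ has $|S_{i+1}|\le p^{\delta k}|S_i|$. By Cauchy's inequality,
\[
\rho_i^2|S_i|^2\le\sum_{w,w'\in S_i}|\widehat\sigma(w-w')|.
\]
Thus at least $\rho_{i+1}|S_i|^2$ pairs have their difference in $S_{i+1}$, and $S_i$ has $\gtrsim|S_i|^3$ additive quadruples. By (C), some $S'\subseteq S_i$ satisfies $|S'|\gtrsim p^{(\tau+\gamma/2)k}$ and $|5S'-4S'|\lesssim|S'|$.

Let $n_a$ be the largest size of the intersection of $S'$ with a coset of $V_a$. Choose $h\in[0,k]$ to maximise $n_hp^{-\tau h}$, and let $S$ be an intersection of size $n_h$. Then $p^{th}\ge n_h\ge|S'|p^{-\tau k}\ge p^{\gamma k/4}$. Moreover $S'$ meets at least $|S'|/n_{h-v}$ cosets of $V_{h-v}$, whence
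\[
|(4S'-4S')\cap V_{h-v}|\le|5S'-4S'|\,n_{h-v}/|S'|\lesssim p^{-\tau v}|S|.
\]
This implies \eqref{3.1}.
\end{proof}

By a \emph{triple} we mean $(w,I,J)$, where $w\in W$, $v(w,\Z_p)\le h-2$, and $I$ and $J$ are critical for $w$. Its \emph{type} records the depths $a,b$ of $I,J$, and the values of $v(w,\cdot)$ along the two chains of discs from $\Z_p$ to $I$ and to $J$. There are $O_k(1)$ types. Write $v_0=v(w,\Z_p)$, $v_1=v(w,I)$ and $v_2=v(w,J)$. A triple is \emph{covered} by a box that contains $I\times J$. For the rest of this section, all boxes have depths at most $h$.

\begin{lemma}\label{L3.3}
There is a family $\cD_0$ of boxes with $\sum_{B\in\cD_0}|B|^{1/2}\le p^{-3\delta k}$ such that the number of triples of any given type not covered by a member of $\cD_0$ is
\begin{equation}\label{3.2}
\lesssim|S|\,p^{-\tau v_0-(v_1+v_2-2v_0-a-b)/2}.
\end{equation}
\end{lemma}

\begin{proof}
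Fix a type, and let $\cT$ initially be the set of all its triples. Call a box $B$ heavy if it covers at least $p^{4\delta k}|B|^{1/2}|\cT|$ members of $\cT$. Boxes of one shape are disjoint, so the sum of $|B|^{1/2}$ over heavy boxes is $\ll p^{-4\delta k}$. If the heavy boxes cover more than half of $\cT$, put them in $\cD_0$, remove the covered triples from $\cT$, and repeat. The process ends after $O_k(\log p)$ rounds. Doing this for every type produces a family $\cD_0$ with the required bound. It remains to estimate the size of the final set $\cT$, which we may suppose non-empty.

Choose $(w,I,J)$ uniformly from the members of $\cT$ covered by no heavy box. These form at least half of $\cT$. Independently choose $\omega$ uniformly from $W$, and put $\tilde\omega=\omega+w$. By \eqref{3.1} with $v=0$, the mutual information of $\tilde\omega$ and the triple is
\begin{equation}\label{3.3}
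H(\tilde\omega)-H(\omega)=O(\delta k).
\end{equation}

The two chains leading to $I$ and $J$ have $m=a+b$ steps in all. By Lemma \ref{L2.3}(i) we can interleave them, in a manner depending only on the type, so that the increments of $v(w,\cdot)$ satisfy $t>i_1\ge\ldots\ge i_m\ge1$. Suppose that step $r$ passes from a disc $D_r^+$ to the child $D_r$ with last digit $\xi_r$, and put $e_r=v(w,D_r^+)$. Then
\begin{equation}\label{3.4}
\sum_{r=1}^m(i_r-1)=v_1+v_2-2v_0-a-b.
\end{equation}
The digits $\xi_1,\ldots,\xi_r$ specify a box of measure $p^{-r}$ that is not heavy, so each of their values has probability at most $2p^{4\delta k-r/2}$. Put $\theta_r=H(\xi_r\mid\tilde\omega,\xi_1,\ldots,\xi_{r-1})$. In view of \eqref{3.3},
\begin{equation}\label{3.5}
\theta_1+\ldots+\theta_r=H(\xi_1,\ldots,\xi_r)-O(\delta k)\ge r/2-O(\delta k).
\end{equation}

Define random variables
\[
C_0=\dot\omega\bmod p^{v_0},\qquad C_r=\bigl(C_{r-1},\ \xi_r,\ \dot\omega_{D_r}\bmod p^{e_r+i_r}\bigr).
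\]
They are unchanged when $\omega$ is replaced by $\tilde\omega$. Condition on $C_{r-1}$. This fixes $D_r^+$, and it fixes $\dot\omega_{D_r^+}$ modulo $p^{e_r}$. Choose a representative $G$ of the latter class, and define $u\in\F_p[T]$ by
\[
\dot\omega_{D_r^+}\equiv G+p^{e_r}u\pmod{p^{e_r+1}}.
\]
Define $\tilde u$ from $\tilde\omega$ in the same way. Then $u\ne\tilde u$, because $v(w,D_r^+)=e_r$. The substitution $T\mapsto\xi_r+pT$ multiplies the $l$-th Taylor coefficient at $\xi_r$ by $p^l$. Hence $C_r$ determines the first $i_r$ Taylor coefficients of $u$ at $\xi_r$, and those of $\tilde u$ are the same. Also, $u$ and $\xi_r$ are conditionally independent, since $\omega$ is independent of the triple. Lemma \ref{L2.2} therefore gives
\begin{equation}\label{3.6}
H(C_r\mid C_{r-1})\ge(i_r+1)H(\xi_r\mid\tilde u,C_{r-1})-o(1)\ge(i_r+1)\theta_r-o(1).
\end{equation}

Write $\xi=(\xi_1,\ldots,\xi_m)$. The variable $C_m$ is a function of $(\omega,\xi)$, and also of $(\tilde\omega,\xi)$. By the submodularity of entropy,
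\[
H(\omega)+H(w,I,J)=H(\omega,\tilde\omega,\xi)\le H(\omega,\xi)+H(\tilde\omega,\xi)-H(C_m).
\]
Here $H(\omega,\xi)=H(\omega)+\sum\theta_r+O(\delta k)$ and $H(\tilde\omega,\xi)=H(\tilde\omega)+\sum\theta_r$. On inserting \eqref{3.6}, we find that
\[
\log_p|\cT|\le H(\tilde\omega\mid C_0)-\sum_{r=1}^m(i_r-1)\theta_r+O(\delta k).
\]
By \eqref{3.1}, the first term is at most $\log_p|S|-\tau v_0+O(\delta k)$. The numbers $i_r-1$ are non-negative, non-increasing and less than $t$. Partial summation and \eqref{3.5} thus show that the sum is at least $\frac12\sum(i_r-1)-O(\delta k)$. Now \eqref{3.2} follows from \eqref{3.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3.1}]
Among the families $\cD$ of boxes such that each member of $\cD_0$ lies in a member of $\cD$, choose one minimising $\sum_{B\in\cD}|B|^{1/2}$. We claim that for every box $A$,
\begin{equation}\label{3.7}
\sum_{B\in\cD}|A\cap B|^{1/2}\ll|A|^{1/2}.
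\end{equation}
The members $B$ of a given shape that meet $A$ lie in a common box $A^+$, obtained by taking the smaller of the two depths in each coordinate, and $|A\cap B|/|A|=|B|/|A^+|$. The sum of $|B|^{1/2}$ over these members is at most $|A^+|^{1/2}$, since otherwise we could replace them by $A^+$. This proves \eqref{3.7}.

Let $g$ be the indicator function of the set of points of $(\Z_p^\times)^2$ lying in no member of $\cD$, and put
\[
\widehat g(w)=\iint g(x,y)e(w(x)-w(y))\d x\d y.
\]
As $d\ge\frac12$, the union of $\cD$ has $\sigma$-measure at most $p^{-2\delta k}$. Hence there are unimodular numbers $c_w$ for which $\Phi=\sum_{w\in S}c_we(w(x)-w(y))$ satisfies $\int g\Phi\d\sigma\gtrsim|S|$. Both $g$ and $\Phi$ are constant on boxes of shape $(h,h)$. Cauchy's inequality and the hypothesis on $\sigma$ give
\begin{equation}\label{3.8}
|S|^2\lesssim p^{(2-2d)h}\iint g|\Phi|^2\d x\d y\le p^{(2-2d)h}|S|\sum_{w\in W}|\widehat g(w)|.
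\end{equation}

By \eqref{3.1}, the elements with $v(w,\Z_p)\ge h-1$ contribute $\lesssim p^{-\tau h}|S|$ to the last sum. For any other $w$, Lemma \ref{L2.3}(ii) divides $(\Z_p^\times)^2$ into products $A$ of two terminal discs. Their parents form a triple $(w,I,J)$, and each triple arises at most $p^2$ times. If the triple is covered by a member of $\cD_0$, then $g$ vanishes on $A$.

Otherwise, expand $\prod_{B\in\cD}(1-1_B)$. A non-empty intersection of boxes is an intersection of at most two of them, and a point lies in $O_k(1)$ members of $\cD$. Thus $g1_A$ is a linear combination, with coefficients $O_k(1)$, of the indicator functions of the boxes $A'$ of the form $A$ or $A\cap B_1\cap B_2$ with $B_1,B_2\in\cD$. Two applications of \eqref{3.7} give $\sum|A'|^{1/2}\ll|A|^{1/2}\le p^{-(a+b)/2}$. By Lemma \ref{L2.3}(ii), the integral of $e(w(x)-w(y))$ over $A'$ vanishes unless $|A'|\le p^{v_1+v_2-2h+2t}$. The contribution of the triple to $\widehat g(w)$ is consequently
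\[
\lesssim p^{-(a+b)/2+(v_1+v_2)/2-h}.
\]
Multiplying by \eqref{3.2}, we see that each type contributes
\[
\lesssim|S|p^{-\tau v_0-(h-v_0)}\le|S|p^{-\tau h}.
\]
Now \eqref{3.8} yields $1\lesssim p^{-\gamma h/2}$. Since $h\ge\gamma k/(4t)$, this is impossible when $\delta$ is sufficiently small.
\end{proof}

\section{Large values in a fibre}\label{S4}
In this section $k^3\le j\le n$, $Y=P^{j+1}$ and $\lambda\ge k^3$. We fix a set $\Omega\subseteq\{1,\ldots,n\}$ and primes $p_i\in\cP_i$ for $i\in\Omega$, and we write $m_\Gamma=\prod_{i\in\Gamma}p_i$. The group
\[
G_i=\{w\in\T^{\cK}:p_i\circ w=0\}
\]
has order $p_i^K\le P^{K+1}$, and lies in the group $V_k$ belonging to $p_i$. For a weight $\nu_i$ on $G_i$, put
\[
\widehat\nu_i(x,y)=\sum_w\nu_i(w)e(w(x)-w(y)).
\]

\begin{lemma}\label{L4.1}
Let $0<\gamma<\frac12$ and $0\le\ell\le\frac12-\gamma$, and let $k$ be large in terms of $t$ and $\gamma$. Suppose that $U\subseteq\Omega$ has $|U|\ge\gamma jk^{-2/3}$, and that the atoms of $\nu_i$ are at most $P^{-(2\ell+\gamma)k}$ for $i\in U$. Then
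\[
\sum_{\substack{1\le x,y\le Y\\(xy,m_U)=1}}\ \prod_{i\in U}|\widehat\nu_i(x,y)|\ll P^{(2-2\ell-\gamma/2)j}.
\]
\end{lemma}

\begin{proof}
Put $d=1-\ell-\gamma/4$, and let $\cB$ be the symmetric set of pairs in the sum for which the product is at least $P^{-2j}$. It suffices to derive a contradiction from $|\cB|>P^{2dj}$. Take $\eta$ from Theorem \ref{T3.1} with $\gamma/4$ in place of $\gamma$, and put $\theta=\eta/10$.

Let $\deg y$ be the number of $x$ with $(x,y)\in\cB$. There are a number $D=P^{c_1j}\in[1,Y]$ and a set $\cB'\subseteq\cB$ with $|\cB'|\gg|\cB|/\log P$, on which $\deg x\le\deg y$ and $D\le\deg y<2D$. Define weights
\[
\pi(y)=\frac{\deg y}{|\cB|},\qquad\mu_y(x)=\frac{1_{\cB'}(x,y)}{\deg y},\qquad\bar\mu=\sum_y\pi(y)\mu_y.
\]
The atoms of $\mu_y$ are at most $P^{-c_1j}$, and those of $\bar\mu$ are at most $2P^{-c_2j}$, where $c_2=2d-c_1$. Both $c_1$ and $c_2$ lie in $[0,2]$.

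Consider any weight $\mu$ on $[1,Y]\cap\Z$ with atoms at most $2P^{-cj}$, where $0\le c\le2$. When $a\le k$ is a positive multiple of $\lceil\theta k\rceil$, call a class modulo $p_i^a$ heavy if its mass is at least $P^{\theta k-ca}$. There are at most $P^{ca-\theta k}$ such classes. Put $r=\lceil(j+1)/a\rceil$. By the Chinese remainder theorem, the integers lying in heavy classes modulo $p_i^a$ for $r$ given indices $i$ have mass at most
\[
2P^{-cj+r(ca-\theta k)}\le2P^{2k+2-\theta j}\le1/P.
\]
So, outside a set of mass $O_k(1/P)$, an integer lies in a heavy class for at most $2j/(\theta^2k)$ indices $i$. We apply this to each $\mu_y$ and to $\bar\mu$. Also, a pair in $\cB$ has $|\widehat\nu_i(x,y)|^2<P^{-\theta k}$ for at most $4j/(\theta k)$ indices.

These numbers are small compared with $|U|$. Hence there are $i\in U$ and $\cB''\subseteq\cB'$, with $|\cB''|\ge\frac12|\cB'|$, such that for $(x,y)\in\cB''$ one has $|\widehat\nu_i(x,y)|^2\ge P^{-\theta k}$, and $x$ lies in no heavy class for $\mu_y$ or $\bar\mu$ at the prime $p=p_i$. Let $\sigma_y$ be the restriction of $\mu_y$ to the $x$ with $(x,y)\in\cB''$, and put
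\[
\sigma=\sum_y\pi(y)\,\sigma_y\times\sigma_y.
\]
Let $I$ be a disc of depth $a\le k$. Rounding $a$ down to a multiple of $\lceil\theta k\rceil$, we obtain
\[
\sigma_y(I)\le P^{4\theta k-c_1a},\qquad\sum_y\pi(y)\sigma_y(I)\le P^{4\theta k-c_2a}.
\]
Thus $\sigma(I\times I)\le P^{8\theta k-2da}\le p^{\eta k}|I|^{2d}$. Since $\sigma(I\times J)^2\le\sigma(I\times I)\sigma(J\times J)$, the weight $\sigma$ satisfies the hypothesis of Theorem \ref{T3.1}.

The kernel $|\widehat\nu_i(x,y)|^2$ is the Gram matrix of a family of vectors of length at most $1$. Cauchy's inequality therefore gives
\[
\int|\widehat\nu_i|^2\d\sigma\ge\sum_y\pi(y)\Bigl(\sum_x\sigma_y(x)|\widehat\nu_i(x,y)|^2\Bigr)^2\ge\Bigl(P^{-\theta k}\frac{|\cB''|}{|\cB|}\Bigr)^2\ge2p^{-\eta k}.
\]
The left hand side equals $\sum_{w,w'}\nu_i(w)\nu_i(w')\widehat\sigma(w-w')$. So at least $p^{-\eta k}P^{(2\ell+\gamma)k}$ elements $w$ have $|\widehat\sigma(w)|\ge p^{-\eta k}$. Theorem \ref{T3.1} allows only $p^{(2\ell+3\gamma/4)k}$, and as $\eta<\gamma/8$ we have a contradiction.
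\end{proof}

Let $\cS$ be a non-empty subset of $\prod_{i\in\Omega}G_i$. We call $\Gamma\subseteq\Omega$ \emph{visible} if there is a function $\Psi$, with $\Psi\ge P^{-\lambda}$ throughout $\cS$, which is a convex combination of functions of the form
\begin{equation}\label{4.1}
\bw\mapsto\Bigl|\sum_{\substack{1\le x\le Y\\(x,m_\Gamma)=1}}c_x\,e\Bigl(\sum_{i\in\Gamma}w_i(zx)\Bigr)\Bigr|,
\end{equation}
where $(z,m_\Gamma)=1$, $|c_x|\le P^{-j}$ and $\sum|c_x|\le1$. From now on we put
\[
Z=10^{15}t^9.
\]
The next lemma uses conditioning to produce approximate independence, a device found for instance in \cite{RT}.

\begin{lemma}\label{L4.2}
Put $\ell=\lambda/j$ and $N=|\Omega|$. Suppose that $1/Z\le\ell\le2t/(4t+1)$ and $N\ge j/(3tZ)$. For each $\Gamma\subseteq\Omega$, let $E(\Gamma)\subseteq\Gamma$ be such that $\Gamma\setminus E(\Gamma)$ is visible, and let $\pi_b$ be the average of $|E(\Gamma)|/b$ over the sets $\Gamma$ of size $b$. Then
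\[
\log_P|\cS|\le3\ell kN+(K+1)\sum_{b=1}^N\pi_b.
\]
\end{lemma}

\begin{proof}
Put $\gamma=1/(10tZ)$ and $u=\lceil jk^{-2/3}\rceil$, and let $\bw$ be uniform on $\cS$. Denote by $\eta_b$ the average of $H(w_i\mid\bw_\Gamma)$ over $|\Gamma|=b-1$ and $i\notin\Gamma$. Then
\[
K+1\ge\eta_1\ge\ldots\ge\eta_N\ge0,\qquad\eta_1+\ldots+\eta_N=\log_P|\cS|.
\]
Call $b\in[0,N-1]$ stable if $b\le N-u$ and $u(\eta_{b+1}-\eta_{b+u})\le jk^{-1/6}$. The differences $\eta_{b+1}-\eta_{b+u}$ have sum at most $u(K+1)$, and $K+1\le2tk$. So the number of unstable $b$ is at most
\[
u+u^2(K+1)k^{1/6}/j\le9tjk^{-1/6}\le\gamma N.
\]

Fix a stable $b$. Choose disjoint sets $\Gamma,U\subseteq\Omega$ of sizes $b,u$ uniformly and independently of $\bw$, and put
\[
\iota_i=-\log_P\Pr(w_i\mid\bw_\Gamma),\qquad\Delta=\sum_{i\in U}\iota_i+\log_P\Pr(\bw_U\mid\bw_\Gamma).
\]
Then $\E\Delta=u\eta_{b+1}-(\eta_{b+1}+\ldots+\eta_{b+u})\le jk^{-1/6}$, and $\E P^{-\Delta}\le1$. By \eqref{2.1} and Markov's inequality, $\Pr(\Delta>\gamma j/4)\le\gamma/2$. Let
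\[
U'=\{i\in U\setminus E(\Gamma\cup U):\iota_i\ge(2\ell+\gamma)k\}.
\]

We claim that the event that $\Delta\le\gamma j/4$ and $|U'|\ge\gamma u$ has probability at most $1/P$. If not, we can fix $\Gamma$, $U$ and $\bw_\Gamma$ so that the event occurs, with one specified set $U'$, with conditional probability at least $2^{-u}/P$. For $i\in U$, let $\nu_i$ be the conditional law of $w_i$. When $i\in U'$, discard its atoms of mass exceeding $P^{-(2\ell+\gamma)k}$. By the bound on $\Delta$, the product $\nu$ of these weights gives the event mass $\gg P^{-1-\gamma j/4}$.

Let $\Psi$ be the function attached to the visible set $(\Gamma\cup U)\setminus E(\Gamma\cup U)$. With $\bw_\Gamma$ fixed it depends only on $\bw_U$, and
\[
\int\Psi^2\d\nu\gg P^{-2\ell j-\gamma j/4-1}.
\]
On the other hand, expand the square of \eqref{4.1}, integrate, and bound the factors with $i\notin U'$ by $1$. The map $w\mapsto z\circ w$ permutes $G_i$ for $i\in U'$, so Lemma \ref{L4.1} and convexity show that the integral is $\ll P^{-2\ell j-\gamma j/2}$. This contradiction proves the claim.

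It follows that $\E|U'|\le2\gamma u$. Also $\E|U\cap E(\Gamma\cup U)|=u\pi_{b+u}$, and $\E\max(\iota_i-K-1,0)=o(1)$ by \eqref{2.1}. Since $u\eta_{b+1}=\E\sum_{i\in U}\iota_i$, we obtain
\[
\eta_{b+1}\le(2\ell+\gamma)k+(K+1)(\pi_{b+u}+2\gamma)+o(1).
\]
Sum over the stable $b$, and use $\eta_{b+1}\le K+1$ for the others. The lemma follows because $\gamma k+3\gamma(K+1)\le7t\gamma k\le\frac7{10}\ell k$.
\end{proof}

When $\lambda/j$ is very small we argue instead as in \cite[\S3]{CD}.

\begin{lemma}\label{L4.3}
Let $1\le M\le k^{1/3}$, and suppose that $m=m_\Gamma$ satisfies $m^k\le Y^M$. If $m\circ w=0$ and $w$ has order $q$, then
\[
\sum_{\substack{1\le x\le Y\\(x,m)=1}}e(w(x))\ll Y\bigl(q^{-1/(3t)}+Y^{-1/(10^4t^3M^2)}\bigr).
\]
\end{lemma}

\begin{proof}
If a phase $w\in V_h$ has order $p^h$, its average over $\Z_p^\times$ is $O_k(p^{-h/(3t)})$. For $h=1$ this follows from Weil's bound. For $h\ge2$, only the $x$ with $p^{\lfloor h/2\rfloor}\mid\dot w(x)$ contribute. By Lemma \ref{L2.3}(i), the first $\lceil h/(3t)\rceil$ increments along the chain containing such an $x$ are positive, and so these $x$ have measure $O_k(p^{-h/(3t)})$. When $q\le Y^{1/2}$ the summand has period $qm\le Y^{3/4}$, and the lemma follows from the Chinese remainder theorem.

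Suppose then that $q>Y^{1/2}$, and put $D=\lceil20tM\rceil$. Let $w^\sharp$ consist of the terms of $w$ of degree exceeding $D$. Its order is $\prod_{p\mid m}p^{h_p}\ge qm^{-D}\ge Y^{2/5}$. Put
\[
a_p=\lceil h_p/D\rceil+D,\qquad B=\prod_{p\mid m}p^{a_p},\qquad Q_i=\prod_{p\mid m}p^{\max(h_p-ia_p,0)}.
\]
Then $B\le Y^{M/D}m^{D+1}\le Y^{1/(10t)}$ and $Q_D=1$. Write $x=\xi+By$ with $(\xi,m)=1$. The terms of degree at most $D$ in $w$ are then constant modulo $1$. The coefficient of $y^i$ in $w^\sharp(\xi+By)$ has a denominator $q_i$ dividing $Q_i$.

Suppose that $w^\sharp$ has $t'$ terms, and let $i\le D$. The matrix with entries $\binom{l}{i+c}$, where $l$ runs over their degrees and $1\le c\le t'$, has determinant
\[
\pm\prod_ll(l-1)\cdots(l-i)\prod_{l<l'}(l'-l)\Big/\prod_c(i+c)!\,.
\]
This is a unit at each $p\mid m$, and hence $Q_{i+t}\mid q_{i+1}\cdots q_{i+t}$. Now $Q_{t+1}\ge Y^{2/5}B^{-t-1}\ge Y^{1/5}$. Take the largest $i\ge1$ with $Q_{i+t}\ge Y^{1/10}$, so that $Q_{i+1}\le B^tQ_{i+t+1}\le Y^{1/5}$. We find an index $c$ with $2\le c\le D$ and $Y^{1/(10t)}\le q_c\le Y^{1/5}$. The variable $y$ runs over an interval of length $\gg Y^{9/10}$, so (A) saves a factor $Y^{1/(20tD^2)}$ in each class $\xi$. Since $D\le21tM$, this suffices.
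\end{proof}

\begin{lemma}\label{L4.4}
Suppose that $\Gamma$ is visible, that $1\le M\le k^{1/3}$ and $m_\Gamma^k\le Y^M$, and that $j\ge3\cdot10^4t^3M^2\lambda$. Then the projection of $\cS$ to $\prod_{i\in\Gamma}G_i$ has at most $P^{13t^2\lambda}$ elements.
\end{lemma}

\begin{proof}
If the projection has $R$ elements, then one of the functions \eqref{4.1} is at least $\frac12P^{-\lambda}$ at $R_1\ge\frac12P^{-\lambda}R$ of them. There are $O_k(P^{9t^2\lambda})$ phases $w$ with $m_\Gamma\circ w=0$ and order at most $P^{9t\lambda}$. For the others, the sum in Lemma \ref{L4.3} is $O_k(YP^{-3\lambda})$. As $\sum|c_x|^2\le P^{-j}$, duality and Cauchy's inequality give
\[
R_1^2P^{-2\lambda}\ll P^{-j}Y\bigl(R_1P^{9t^2\lambda}+R_1^2P^{-3\lambda}\bigr).
\]
The last term may be absorbed on the left, whence $R\ll P^{(9t^2+3)\lambda+1}$.
\end{proof}

\section{The mean value estimate}\label{S5}
For $0\le j\le n$ and $L\ge1$, put
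\[
f_j(\alpha)=|\cM_j|^{-1}\sum_{x\in\cM_j}e(\alpha(x)),\qquad\mathfrak E_j(L)=\{\alpha\in\T^{\cK}:|f_j(\alpha)|\ge1/L\}.
\]
Write $M(\zeta)=\min(\zeta,k)^{1/3}$, and define the decreasing function
\[
\chi(\zeta)=\begin{cases}4k/\zeta&\text{when $2\le\zeta\le Z$},\\75t^2k/(\zeta M(\zeta))&\text{when $\zeta>Z$}.\end{cases}
\]
Then $\zeta\chi(\zeta)\le4k$, and
\[
\int_Z^n\chi(\zeta)\d\zeta\le75t^2k(3Z^{-1/3}+k^{-1/3}\log n)\le k.
\]
Finally, put $s_1=2K+6k+4k\log Z$ and
\[
\Theta(j,\lambda)=\lambda\Bigl(2K+5k+\int_2^{\max(2,j/\lambda)}\chi(\zeta)\d\zeta\Bigr).
\]
This function is continuous and piecewise differentiable, and for $\lambda\ge1$ we have
\begin{equation}\label{5.1}
\Theta(j,\lambda)\le s_1\lambda,\qquad K+2\le\partial\Theta/\partial\lambda\le s_1.
\end{equation}

\begin{lemma}\label{L5.1}
With $\lambda=k^3+\log_PL$, one has $\meas\mathfrak E_j(L)\le P^{\Theta(j,\lambda)-Kj}$.
\end{lemma}

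\begin{proof}
We use induction on $j$. Put $\zeta=j/\lambda$. If $\zeta\le2+1/t$, then $Kj\le(2K+k)\lambda$ and the bound is trivial. Otherwise set
\[
N=\begin{cases}\lfloor\lambda/(2t)\rfloor&\text{when $\zeta\le Z$},\\\lfloor M(\zeta)j/(4k)\rfloor&\text{when $\zeta>Z$},\end{cases}
\]
and put $j'=j-N$ and $\Omega=\{j'+1,\ldots,j\}$. In both cases $j'\ge5j/6$ and $j'\ge(2+\frac1{2t})\lambda$. We shall apply \S\ref{S4} with $j'$ in place of $j$.

The sum $f_j(\alpha)$ is the average of $f_{j'}(m\circ\alpha)$ over $m\in\cM(\Omega)$. So for each $\alpha\in\mathfrak E_j(L)$ there is a power of two $L'\in[1,4L]$ such that the set
\[
\cG(\alpha)=\{m\in\cM(\Omega):m\circ\alpha\in\mathfrak E_{j'}(L')\}
\]
has density at least $\rho=L'/(L\log^2P)$ in $\cM(\Omega)$. Fix $L'$, let $\mathfrak E$ be the set of $\alpha$ with this property, and write $\rho=P^{-\kappa}$.

Let $\alpha\in\mathfrak E$ and $m\in\cG(\alpha)$. For $\Gamma\subseteq\Omega$, let $\rho_\Gamma$ be the density of $\cG(\alpha)$ among the $z\in\cM(\Omega)$ whose prime factors agree with those of $m$ at all indices outside $\Gamma$. Thus $\rho_\emptyset=1$ and $\rho_\Omega\ge\rho$. When $\Gamma'\subseteq\Gamma$, the average of $\rho_\Gamma/\rho_{\Gamma'}$ over $m\in\cG(\alpha)$ is at most $1$. Hence, for at least half of these $m$,
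\begin{equation}\label{5.2}
\rho_{\Gamma'}\ge\tfrac123^{-N}\rho_\Gamma\qquad(\Gamma'\subseteq\Gamma\subseteq\Omega).
\end{equation}
We call such pairs $(\alpha,m)$ good.

For a good pair, classify the $z\in\cG(\alpha)$ counted by $\rho_\Gamma$ according to the exact set of indices in $\Gamma$ at which $z$ and $m$ agree. Let $E(\Gamma)$ be a set that occurs most often. For $i\in E(\Gamma)$ we have $\rho_{\Gamma\setminus\{i\}}\ge2^{-N}P\rho_\Gamma$. Remove the elements of $\Omega$ one at a time. By \eqref{5.2}, there are at most $\kappa+1$ steps at which the element removed from the current set $\Gamma$ lies in $E(\Gamma)$. Averaging over all orders of removal gives the first of the bounds
\begin{equation}\label{5.3}
\sum_{b=1}^N\pi_b\le\kappa+1,\qquad|E(\Omega)|\le\kappa+1,
\end{equation}
with $\pi_b$ as in Lemma \ref{L4.2}. The second follows from $1\ge\rho_{\Omega\setminus E(\Omega)}\ge2^{-N}P^{|E(\Omega)|}\rho$.

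Now fix $m$ and the function $E$, for which there are $O_k(1)$ possibilities. Consider the $\alpha$ in a single fibre of $\alpha\mapsto m\circ\alpha$ such that $(\alpha,m)$ is good and gives rise to $E$. They have the form $\alpha_0+\sum_{i\in\Omega}w_i$, with $\bw$ in a set $\cS\subseteq\prod G_i$. For $\Gamma\subseteq\Omega$, let $\Psi$ be the average of $|f_{j'}(z\circ\alpha)|$ over all $z\in\cM(\Omega)$ that differ from $m$ at precisely the indices in $\Gamma\setminus E(\Gamma)$. On $\cS$ we have $\Psi\ge2^{-N}\rho_\Gamma/L'\ge P^{-\lambda}$, by \eqref{5.2}. Moreover $z\circ w_i=0$ when $p_i\mid z$, and the elements of $\cM_{j'}$ are coprime to $m$. Thus $\Gamma\setminus E(\Gamma)$ is visible.

We claim that
\begin{equation}\label{5.4}
|\cS|\le\rho^{-K-1}P^{N\chi(\zeta)-1}.
\end{equation}
If $\zeta\le Z$, this follows from Lemma \ref{L4.2} and \eqref{5.3}, because $3k\lambda/j'\le\frac9{10}\chi(\zeta)$ and $N\chi(\zeta)\ge10(K+2)$. If $\zeta>Z$, put $M=M(\zeta)$. Then $M^2\le\zeta/(10^5t^3)$ and $m^k\le P^{Mj/4+k}\le P^{Mj'}$, so Lemma \ref{L4.4} applies to $\Omega\setminus E(\Omega)$. With \eqref{5.3} it gives
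\[
\log_P|\cS|\le(K+1)(\kappa+1)+13t^2\lambda.
\]
Since $N\chi(\zeta)\ge15t^2\lambda$, we again have \eqref{5.4}.

Each fibre has $m^K\ge P^{KN}$ elements, and those that meet our set of $\alpha$ lie above $\mathfrak E_{j'}(L')$. Counting the good pairs in two ways, we obtain
\[
\rho\meas\mathfrak E\ll\rho^{-K-1}P^{N\chi(\zeta)-1-KN}\meas\mathfrak E_{j'}(L').
\]
The inductive hypothesis and \eqref{5.1} give
\[
\meas\mathfrak E_{j'}(L')\ll(L'/L)^{K+2}P^{\Theta(j',\lambda)-Kj'}.
\]
As $\chi$ is decreasing, $\Theta(j',\lambda)+N\chi(\zeta)\le\Theta(j,\lambda)$. On summing over $L'$ we conclude that
\[
\meas\mathfrak E_j(L)\ll(\log P)^{2K+5}P^{\Theta(j,\lambda)-Kj-1},
\]
which completes the induction when $P$ is large.
\end{proof}

A small power of $X$ remains to be removed. For this we use a classical Weyl sum, in the manner of \cite{Dav}. Put
\[
g(\alpha)=\sum_{1\le x\le X}e(\alpha(x)),\quad S(q,a)=q^{-1}\sum_{x=1}^qe(a(x)/q),\quad v(\beta)=\int_0^1e(\beta(x))\d x.
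\]
By \cite[Theorem 7.2]{Vau}, when $\alpha_l=a_l/q+\beta_lX^{-l}$ one has
\begin{equation}\label{5.5}
g(\alpha)=XS(q,a)v(\beta)+O\bigl(q(1+\max_l|\beta_l|)\bigr).
\end{equation}
By \cite[Theorems 1.3, 1.4, 2.4 and 2.5]{ACK}, both
\begin{equation}\label{5.6}
\int_{\R^t}|v(\beta)|^s\d\beta\qquad\text{and}\qquad\sum_{q=1}^\infty\ \sum_{\substack{a\bmod q\\(q,a)=1}}|S(q,a)|^s
\end{equation}
converge for even $s>K+2$.

\begin{proof}[Proof of Theorem \ref{T1.2}]
Note that $s_1=2K+O(k\log2t)$, with an absolute constant. By the trivial bound for $F$, it suffices to treat the least even $s\ge s_1+3$, and we have $s\le k^2$. Lemma \ref{L5.1} and \eqref{5.1} give $\meas\mathfrak E_n(L)\le L^{s_1}P^{k^3s_1-Kn}$, whence
\[
\oint|f_n|^{s-2}\d\alpha\ll P^{k^3s_1-Kn}.
\]
An even moment of $F$ counts solutions of a system of equations, so it does not decrease when we allow all $y\le P^{1/2}$ in the definition of $\cA(X)$. By Minkowski's inequality and the choice $n=k^{10}$,
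\begin{equation}\label{5.7}
\oint|F|^{s-2}\d\alpha\le(P^{1/2}X)^{s-2}\oint|f_n|^{s-2}\d\alpha\ll X^{s-2-K+1/k^3}.
\end{equation}

For the same reason, the integral $\mathcal I=\oint|F|^s\d\alpha$ is at most $\oint|g|^2|F|^{s-2}\d\alpha$. Let $\mathfrak N$ be the set of $\alpha$ having an approximation as in (B). By (B) and \eqref{5.7}, its complement contributes $O(X^{s-K})$. From \eqref{5.5} and \eqref{5.6} we have $\int_{\mathfrak N}|g|^s\d\alpha\ll X^{s-K}$. H\"older's inequality now gives
\[
\mathcal I\ll X^{s-K}+(X^{s-K})^{2/s}\,\mathcal I^{1-2/s},
\]
and hence $\mathcal I\ll X^{s-K}$.
\end{proof}

\section{Application of the circle method}\label{S6}
We now prove Theorem \ref{T1.4}. For $1\le h\le r$, put $\cK_h=\{l\in\cK:r_l\ge h\}$, and let $K_h$ be the sum of its elements, so that $\sum K_h=K^*$. We may assume that $k_0(t)$ increases with $t$. Choose an even number $u_h=2K_h+O(k\log2t)$ for which Theorem \ref{T1.2} applies to $\cK_h$, and put $u=\sum u_h$. If the constant in Theorem \ref{T1.4} is large enough, then $s\ge u+r$.

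Write $F^*(\alpha)=F(\alpha)+F((-1)\circ\alpha)$, and define $g^*$ and $v^*$ likewise. For $\boldsymbol\alpha=(\alpha_h^{(l)})$, let $\gamma_i=\gamma_i(\boldsymbol\alpha)$ be the polynomial whose coefficient of $x^l$ is $\sum_hc_{h,i}^{(l)}\alpha_h^{(l)}$. The number of solutions of \eqref{1.2} in $[-X,X]^s$ is at least
\[
N^*(X)=\oint\prod_{i\le u}F^*(\gamma_i)\prod_{i>u}g^*(\gamma_i)\d\boldsymbol\alpha.
\]
We first separate the system into layers, as in \cite[Theorem 2.1]{BP}.

\begin{lemma}\label{L6.1}
One has $\oint\prod_{i\le u}|F^*(\gamma_i)|\d\boldsymbol\alpha\ll X^{u-K^*}$.
\end{lemma}

\begin{proof}
If $i_1,\ldots,i_r$ index the $r$ largest factors, in decreasing order, then the integrand is at most $\prod_h|F^*(\gamma_{i_h})|^{u_h}$. It therefore suffices to bound the integral of this product for fixed distinct $i_1,\ldots,i_r$. It counts the solutions of
\[
\sum_{h'=1}^rc^{(l)}_{h,i_{h'}}\Sigma_{h'}^{(l)}=0\qquad(1\le h\le r_l,\ l\in\cK),
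\]
where $\Sigma_h^{(l)}$ is the alternating sum of the $l$-th powers of a block of $u_h$ variables from $\pm\cA(X)$. By high non-singularity, the $\Sigma_h^{(l)}$ with $h\le r_l$ are determined by those with $h>r_l$. Choose the blocks in the order $h=r,r-1,\ldots,1$. At stage $h$, the value of $\Sigma_h^{(l)}$ is prescribed for every $l\in\cK_h$. Orthogonality, the triangle inequality and Theorem \ref{T1.2} then leave $O(X^{u_h-K_h})$ choices for this block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.4}]
For fixed $Q\ge1$, let $\mathfrak M(Q)$ consist of the points $\alpha_h^{(l)}=a_h^{(l)}/q+\beta_h^{(l)}X^{-l}$ with $q\le Q$, $(q,\mathbf a)=1$ and $|\beta_h^{(l)}|\le Q$. For large $X$, each $z\in\cM_n$ is coprime to $q$, and $X/z\ge P^{1/4}$. Applying \eqref{5.5} to the sums over $y$, we find that on $\mathfrak M(Q)$,
\[
F^*(\gamma_i)=c_kX(S_iv_i+o(1)),\qquad g^*(\gamma_i)=X(S_iv_i+o(1)),
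\]
where $S_i=S(q,\gamma_i(\mathbf a))$ and $v_i=v^*(\gamma_i(\boldsymbol\beta))$. Restrict the integral in Lemma \ref{L6.1} to $\mathfrak M(Q)$, and let $X\to\infty$. This gives
\[
\Bigl(\sum_{q\le Q}\ \sum_{\substack{\mathbf a\bmod q\\(q,\mathbf a)=1}}\ \prod_{i\le u}|S_i|\Bigr)\int_{|\boldsymbol\beta|\le Q}\prod_{i\le u}|v_i|\d\boldsymbol\beta\ll1,
\]
uniformly in $Q$; compare \cite[Lemma 6.2]{BW}. Both factors are positive and non-decreasing in $Q$. It follows that the singular series and singular integral
\[
\mathfrak S=\sum_{q=1}^\infty\ \sum_{\substack{\mathbf a\bmod q\\(q,\mathbf a)=1}}\ \prod_{i\le s}S_i,\qquad\mathfrak J=\int\prod_{i\le s}v_i\d\boldsymbol\beta
\]
converge absolutely.

Let $\delta>0$. By \cite[Theorems 7.1 and 7.3]{Vau}, one has $S(q,a)\to0$ as $q\to\infty$ with $(q,a)=1$, and $v(\beta)\to0$ as $|\beta|\to\infty$. Together with (B) and \eqref{5.5}, this shows that if $|g^*(\gamma_i)|\ge\delta X$, then the coefficient of $x^l$ in $\gamma_i$ is within $O_\delta(X^{-l})$ of a rational number with denominator $O_\delta(1)$. If that happens for all $i$ with $u<i\le u+r$, then high non-singularity implies that $\boldsymbol\alpha\in\mathfrak M(Q)$, provided that $Q$ is large in terms of $\delta$. By Lemma \ref{L6.1}, the complement of $\mathfrak M(Q)$ thus contributes $O(\delta X^{s-K^*})$ to $N^*(X)$. Letting $X\to\infty$, then $Q\to\infty$, and finally $\delta\to0$, we obtain
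\[
N^*(X)=(c_k^u\mathfrak S\mathfrak J+o(1))X^{s-K^*}.
\]

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities of \eqref{1.2}. By Hensel's lemma, each of these is positive in the presence of a non-singular $p$-adic solution. By homogeneity there is a non-singular real solution in $(-1,1)^s$. Since $\mathfrak J$ converges absolutely, Schmidt's argument, as set out in the proof of \cite[Lemma 6.2]{BW}, then gives $\mathfrak J>0$. This proves Theorem \ref{T1.4}, and with it Theorem \ref{T1.1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number theory and analysis}, de Gruyter, Berlin, 2004.
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.
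\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.
\bibitem{BP} J. Brandes and S. T. Parsell, \emph{Simultaneous additive equations: repeated and differing degrees}, Canad. J. Math. \textbf{69} (2017), 258--283.
\bibitem{BW} J. Brandes and T. D. Wooley, \emph{Optimal mean value estimates beyond Vinogradov's mean value theorem}, arXiv:1901.03153.
\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.
\bibitem{Dav} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.
\bibitem{DW} M. Davidson and T. D. Wooley, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, arXiv:2611.38310.
\bibitem{ESZ} J. S. Ellenberg, J. Solymosi and J. Zahl, \emph{New bounds on curve tangencies and orthogonalities}, Discrete Analysis (2016).
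\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms (2012), 373--387.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.
\bibitem{Woo1997} T. D. Wooley, \emph{On exponential sums over smooth numbers}, J. Reine Angew. Math. \textbf{488} (1997), 79--140.
\bibitem{Woo2012} T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.
\bibitem{Woo2016} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.
\bibitem{Woo2019} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.
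\bibitem{Woo2026a} T. D. Wooley, \emph{The main conjecture for a Vinogradov subsystem}, arXiv:2610.05515.
\bibitem{Woo2026b} T. D. Wooley, \emph{Efficient congruencing in $\mathbb Z[t]$ modulo $t^2$}, arXiv:2611.03487.
\bibitem{Zahl} J. Zahl, \emph{Counting higher order tangencies for plane curves}, Combin. Probab. Comput. \textbf{29} (2020), 310--317.
\end{thebibliography}
\end{document}
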